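\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\A{\mathcal A}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\J{\mathcal J}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\O{\mathcal O}
\def\T{\mathcal T}
\def\AA{\mathbb A}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\a{\alpha}
\def\z{\zeta}
\def\lan{\langle}
\def\ran{\rangle}
\def\ev{\operatorname{ev}}
\def\td{\operatorname{td}}
\def\ch{\operatorname{ch}}
\def\pt{\mathrm{pt}}

\title[Supercongruences]{Supercongruences in Quantum Cohomology and K-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The regularized quantum period of a Fano manifold is a sequence of numbers extracted from its small J-function. We prove that this sequence always satisfies supercongruences of the kind known for binomial coefficients and Ap\'ery numbers. For a manifold of index $i$ and a prime $p\geq 5$, the terms of degrees $ikp^r$ and $ikp^{r-1}$ agree modulo $p^{r\min(i,3)}$. Each of the exponents $1,2,3$ is optimal. The result extends to multi-degrees and to periods of Calabi--Yau complete intersections. In quantum K-theory, the term of degree $md$ is reconstructed from the term of degree $d$, modulo the $\min(i,3)$-th power of the $m$th cyclotomic polynomial, by a formula which does not depend on the manifold.
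\end{abstract}

\maketitle

\section{Formulations}

Let $X$ be a complex Fano manifold with first Chern class $c_1$. Givental's reconstruction theorems \cite{GiR} recover the divisor-generated part of genus-0 quantum cohomology, or of quantum K-theory, from one point of the Lagrangian cone. In practice this point is the small J-function. It serves as the input, and formulas for it are available only for special targets. We show that its pairing with the class of a point obeys arithmetic laws common to all Fano manifolds.

Fix a subgroup $\Lambda\subset H^2(X,\ZZ)$ containing $c_1$. By the {\em degree} of a curve we mean the element of $\Lambda^*=\operatorname{Hom}(\Lambda,\ZZ)$ which it defines. Let $\M\subset\Lambda^*$ consist of all lattice points in the real cone spanned by degrees of curves. This cone is polyhedral, and $c_1$ is positive on its non-zero elements. Put
\[ \kappa:=\min\{c_1(d)\ |\ d\in\M,\ d\neq 0\},\qquad e:=\min(\kappa,3).\]
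For $d\in\M$, consider the point descendent
\[ G_d:=\lan \pt\,\psi^{c_1(d)-2}\ran_{0,1,d},\]
summed over all curve classes of degree $d$. By convention $G_0=1$, and $G_d=0$ when $c_1(d)=1$. Choose any decomposition $c_1=D_1+\cdots+D_l$ into nef classes $D_j\in\Lambda$ (the choice $l=1$ is allowed), and set
\[ N_d:=D_1(d)!\cdots D_l(d)!,\qquad A_d:=N_d\,G_d.\]

\medskip

{\bf Theorem 1.} {\em The numbers $A_d$ are integers. For every prime $p\geq 5$, every $r\geq 1$, and every $d\in\M$,}
\[ A_{p^rd}\equiv A_{p^{r-1}d}\pmod{p^{er}}.\]

\medskip

Let $i$ be the Fano index, so that $c_1=iH$ with $H$ primitive. For $\Lambda=\ZZ H$ we have $\kappa=i$. With $l=1$, the numbers $A_d$ become the coefficients
\[ R_k:=k!\sum_{c_1(\beta)=k}\lan\pt\,\psi^{k-2}\ran_{0,1,\beta}\]
of the {\em regularized quantum period} \cite{CCGGK}, which vanish unless $i$ divides $k$.

\medskip

{\bf Corollary.} {\em For every Fano manifold of index $i$, and all primes $p\geq5$,}
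\[ R_{ikp^r}\equiv R_{ikp^{r-1}}\pmod{p^{r\min(i,3)}}.\]

\medskip

{\tt Example 1.} For $\CC P^{n-1}$ we have $R_{nk}=(nk)!/k!^n$, and for $n\geq3$ the Corollary is the congruence of Jacobsthal and Kazandzidis (see \cite{RZ}) for these multinomial coefficients. Now take $\Lambda=\ZZ H$ and all $D_j=H$. The Grassmannian $Gr(2,5)$ and the ten-dimensional spinor variety give (see \cite{BCKS,Gol}) the two Ap\'ery sequences
\[ \sum_j\binom kj^2\binom{k+j}{j}\qquad\text{and}\qquad\sum_j\binom kj^2\binom{k+j}{j}^2,\]
and Theorem 1 recovers the congruences modulo $p^{3r}$ of Gessel \cite{Ge} and Coster \cite{Cos}. The same modulus applies to every homogeneous space $G/P\neq\CC P^1$ of Picard rank one. For $Gr(2,7)$, the sequence begins with $1,\,5,\,109,\,3317,\,121501,\,4954505$, and $A_5-A_1=5^3\cdot 39636$.

The three exponents in the Corollary cannot be raised, as one sees already for $p=5$ and $k=r=1$:
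\[\begin{array}{lll}
\text{quartic threefold}, & i=1: & R_5-R_1=5\cdot 1195513344;\\
(\CC P^1)^3, & i=2: & R_{10}-R_2=5^2\cdot 46902;\\
\CC P^2, & i=3: & R_{15}-R_3=5^3\cdot 6054.
\end{array}\]

\medskip

In quantum K-theory \cite{Lee}, the role of $G_d$ is played by the rational function
\[ G_d(q):=\frac{1}{1-q}\left\lan\frac{\O_{\pt}}{1-qL}\right\ran^K_{0,1,d},\qquad G_0(q):=1,\]
where $L$ is the cotangent line at the marked point. Up to the factor $1-q$, the series $\sum G_d(q)Q^d$ is the pairing of the small K-theoretic J-function with $\O_{\pt}$. With the notation $(q)_k:=(1-q)\cdots(1-q^k)$, put
\[ A_d(q):=(q)_{D_1(d)}\cdots(q)_{D_l(d)}\ G_d(q).\]
Let $\Phi_m$ denote the $m$th cyclotomic polynomial.

\medskip

{\bf Theorem 2.} {\em Each $A_d(q)$ lies in $\ZZ[q,q^{-1}]$, and $A_d(1)=A_d$. For every $m\geq1$ and $d\in\M$, we have in $\QQ[q,q^{-1}]$:}
\[ A_{md}(q)\equiv A_d(q^{m^2})-\frac{m^2-1}{12}\,A_d'(1)\,(q^m-1)^2\pmod{\Phi_m(q)^{e}}.\]

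\medskip

{\tt Example 2.} For $\CC P^{n-1}$ one has $G_k(q)=(q)_k^{-n}$ by \cite{GiL}. With $l=1$, the polynomial $A_k(q)$ is the $q$-multinomial coefficient $(q)_{nk}/(q)_k^n$. For $n\geq3$, Theorem 2 becomes a form of Straub's $q$-analogue \cite{St1} of Ljunggren's congruence. Thus the formula valid for projective spaces persists, with the same constant $(m^2-1)/12$, for all Fano manifolds of index at least $3$.

\medskip

{\tt Remark.} Supercongruences for Ap\'ery-like sequences have been derived from binomial sums, from rational generating functions, and from Laurent polynomials; see Osburn--Sahu--Straub \cite{OSS}, Straub \cite{St2}, Beukers--Vlasenko \cite{BV}, and, for $q$-analogues, \cite{St3}. When $X$ has a mirror Laurent polynomial with integer coefficients, the integrality of $R_k$ and the congruence modulo $p^r$ follow from standard properties of constant terms. Our proofs use no mirror and no formula for the period. We know of no earlier supercongruences for general Fano manifolds.

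Several ingredients have predecessors. The passage from stable maps to polynomial maps is Givental's \cite{GiH}, and J-functions were interpreted as equivariant volumes of spaces of based maps by Braverman \cite{Bra}. Dimension counts over a very general point were used to prove positivity of point descendents by Starr, in \cite{OAI}, and by Wu; see \cite{Wu} for an account. The relation between poles at roots of unity and multiple covers underlies the work of Givental--Tonita \cite{GiT}. The elementary Step 6 below is close to the proof of the Kazandzidis congruence by Robert--Zuber \cite{RZ}.

\section{Proof of Theorem 1}

We represent $G_d$ as the volume of a cone $Y_d$ with an action of $T=\CC^*$. The fixed locus of $\mu_p\subset T$ in $Y_{pd}$ is $Y_d$. The contribution of this locus can be computed outside a subset of codimension $\kappa$, and each unit of codimension costs a factor $p$.

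\medskip

{\tt Step 1.} Call a map $f:\CC P^1\to X$ {\em free} if $f^*T_X$ is globally generated. Non-constant free maps have $c_1\geq2$. By \cite[II.3]{Ko}, there is a proper closed subset $B\subset X$ containing the images of all non-free maps with $c_1\leq\kappa$, and there is a point $x\notin B$ which lies on no non-free rational curve. Fix $B$ and $x$.

Choose very ample classes $H_1,\dots,H_\rho\in\Lambda$ which span $\Lambda\otimes\QQ$. They define embeddings $X\subset \mathbb P(V_j)$. Let $x_j\in V_j$ be lifts of $x$.

Let $u$ be the coordinate on $\CC P^1$. Denote by $M_d$ the moduli stack of genus-0 stable maps $C\to X\times\CC P^1$ of degree $(d,1)$ such that $C\to\CC P^1$ is an isomorphism near $u=0$, and the point over $u=0$ is mapped to $x$. Its virtual dimension is $c_1(d)$. Such a curve consists of a {\em root} $f:\CC P^1\to X$ of some degree $d_0$, and of {\em trees} of non-zero degrees $d_a$, attached at distinct points $u_a\neq0$. Represent the root by vector polynomials $f_j(u)\in V_j[u]$ without zeros, normalized by $f_j(0)=x_j$, and put
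\[ y_j(u):=f_j(u)\prod_{u_a\neq\infty}(1-u/u_a)^{H_j(d_a)}.\]
This defines a morphism $\pi:M_d\to\AA_d$ (see \cite{GiH}), where $\AA_d$ is the affine space of tuples $(y_j)$ with $\deg y_j\leq H_j(d)$ and $y_j(0)=x_j$. It is proper, being the restriction, over $\AA_d$, of a morphism defined on the whole space of stable maps of degree $(d,1)$. The group $T$ acts by the substitutions $u\mapsto tu$, and $\pi$ is equivariant. All weights of $\AA_d$ are positive.

For $\gamma\in\M$ we have $\AA_{d-\gamma}\subset\AA_d$. Define the closed invariant subset
\[ Y_d:=\bigcup_{\gamma\in\M}\pi(M_{d-\gamma})\ \subset\ \AA_d.\]
The union is finite. A point of $Y_d$ amounts to the following data:
\begin{itemize}
\item a root $f$ of degree $d_0$ with $f(0)=x$;
\item distinct {\em base points} $u_a\in\CC^*$ with degrees $d_a\neq0$, such that some genus-0 stable map of degree $d_a$ passes through $f(u_a)$.
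\end{itemize}
These are subject to the condition $d_\infty:=d-d_0-\sum d_a\in\M$.

\medskip

{\tt Step 2.} Call a point of $Y_d$ {\em good} if $d_\infty=0$, and if $c_1(d_a)=\kappa$ and $f(u_a)\notin B$ for all $a$. Let $U_d$ be the set of good points, $Z_d:=Y_d\setminus U_d$, and $M_d^\circ:=\pi^{-1}(U_d)$.

\medskip

{\bf Lemma 1.} {\em The set $Z_d$ is closed, and $\dim Z_d\leq c_1(d)-\kappa$. The stack $M_d^\circ$ is an unobstructed smooth quasi-projective scheme of pure dimension $c_1(d)$, possibly empty. The map $\pi:M_d^\circ\to U_d$ is proper and birational.}

\medskip

{\tt Proof.} Every curve in $X$ has $c_1\geq\kappa$. Hence a tree with $c_1=\kappa$ consists of a single component, mapped birationally onto its image. If it is attached outside $B$, it is free. The root is free by the choice of $x$. So the maps in $M_d^\circ$ have no automorphisms and no obstructions. The trees of a nearby map are small deformations of some of the given trees, and therefore $M_d^\circ$ is open. All nodes can be smoothed, so the maps without trees are dense in $M_d^\circ$, and $\pi$ is injective on them. The set $Z_d$ is the union of the closed sets $\pi(M_d\setminus M_d^\circ)$ and $\pi(M_{d-\gamma})$, $\gamma\neq0$.

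The roots of degree $d_0$, being free, form a variety of dimension $c_1(d_0)$. Each base point adds at most one parameter. If $f(u_a)\in B$, it adds none, since $f(0)\notin B$ and hence $f^{-1}(B)$ is finite. Put $\epsilon_a=0$ in this case, and $\epsilon_a=1$ otherwise. The stratum with given discrete data then has dimension at most
\[ c_1(d)-c_1(d_\infty)-\sum_a\,(c_1(d_a)-\epsilon_a).\]
All the subtracted terms are non-negative, and on $Z_d$ at least one of them is $\geq\kappa$. \qed

\medskip

In particular, $\dim Y_d\leq c_1(d)$. We write $[Y_d]$ for the sum of the components of dimension $c_1(d)$, that is, for the cycle of the closure of $U_d$.

\medskip

{\tt Step 3.} Let $\ev:M_d^\circ\to X$ be the evaluation of the root at $u=\infty$. This map is $T$-invariant. Denote by $\chi$ the standard character of $T$.

\medskip

{\bf Lemma 2.} {\em Let $m\geq1$.

(a) The substitution $u\mapsto u^m$ identifies the union of all $Y_{d'}$, where $d',\,d-md'\in\M$, with the fixed locus $Y_d^{\mu_m}$. It identifies $Y_d$, $Z_d$, and $M_d^\circ$ with the fixed loci of $\mu_m$ in $Y_{md}$, $Z_{md}$, and $M_{md}^\circ$. Under these identifications, $t\in T$ acts as $t^m$.

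(b) There is an equivariant vector bundle $E$ on $M_d^\circ$ such that
\[ TM_d^\circ=E\otimes\chi,\qquad [E\otimes\chi]-[E]=[\ev^*T_X]-\dim X.\]

(c) The normal bundle to $M_d^\circ$ in $M_{md}^\circ$ is $\N=\bigoplus_{k=1}^{m-1}E\otimes\chi^k$, where now $t$ acts on $E$ as $t^m$.}

\medskip

{\tt Proof.} A point of $Y_d$ is fixed by $\mu_m$ exactly when its root is a function of $u^m$, and its base points form $\mu_m$-orbits on which the degrees are constant. Such a point comes from $Y_{d'}$, where $md'=d-d_\infty$. If $d$ is divisible by $m$, then so is $d_\infty$, and $d_\infty/m\in\M$. A point is good if and only if its image under the substitution is good. This proves the claims about $Y$ and $Z$.

A stable map in $M_d^\circ$ can be pulled back along the cover $u\mapsto u^m$, which is \'etale at the points where trees are attached. The resulting morphism is a bijection of $M_d^\circ$ onto the fixed locus in $M_{md}^\circ$. Both are smooth, so it is an isomorphism.

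For a stable map $\varphi:C\to X\times\CC P^1$ in $M_d^\circ$, let $\T:=L_\varphi^\vee[1]$ be its normal complex, where $L_\varphi$ is the cotangent complex. Away from the trees, $\T=f^*T_X$. The tangent space to $M_d^\circ$ is $H^0(C,\T(-0))$, and the other cohomology groups of $\T(-0)$ vanish. Define $E$ by its fibers $H^0(C,\T(-\infty))$. Multiplication by $u$ is an isomorphism $\T(-\infty)\to\T(-0)$, which gives $TM_d^\circ=E\otimes\chi$. Restriction to $u=\infty$ and to $u=0$ gives the exact sequences
\begin{gather*}
0\to E\to H^0(C,\T)\to\ev^*T_X\to0,\\
0\to E\otimes\chi\to H^0(C,\T)\to T_xX\to0.
\end{gather*}
This proves (b).

The cover $u\mapsto u^m$ is flat, so the normal complex of the pulled-back map is the pull-back of $\T$. The direct image of $\O(-0)$ under the cover is
\[ \O(-0)\ \oplus\ \bigoplus_{k=1}^{m-1}u^k\,\O(-\infty).\]
By the projection formula, the tangent bundle of $M_{md}^\circ$ restricts to $TM_d^\circ\oplus\bigoplus_k u^kE$. This proves (c). \qed

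\medskip

{\tt Step 4.} We use integral equivariant Chow groups, graded by dimension, and put $z:=c_1(\chi)$. By Brion's theorem \cite[Theorem 2.1]{Bri}, for any $T$-scheme $W$ the $\ZZ[z]$-module $A_*^T(W)$ is generated by the classes of invariant subvarieties $V$. They satisfy
\begin{equation}\label{rel} kz\,[V]=[\operatorname{div}h]\end{equation}
whenever $h\neq0$ is a rational function on $V$ with $h(tv)=t^kh(v)$.

The direct image of $\xi\in A_*^T(Y_d)$ in $\AA_d$ has the form $P(z)[\AA_d]$. Define the {\em volume} $\int\xi$ as $P(1)$ divided by the product of the weights of $\AA_d$. By Lemma 1, $\pi_*[M_d]^{vir}=[Y_d]$. The $T$-fixed maps in $M_d$, $d\neq 0$, have a constant root and a single tree at $u=\infty$. The virtual normal bundle of this locus has Euler class $z(z-\psi)$, which accounts for moving and smoothing the node. Virtual localization \cite{GP} therefore yields
\[ \int[Y_d]=G_d.\]

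Let $p$ be a prime, for now arbitrary. For a class $\a$ of dimension $k$ on $Y_{d'}$, denote by $\a^{(p)}$ its image on $Y_d$ under the embedding of Lemma 2(a) with $m=p$. We use the same notation for classes on $M_{d}^\circ$. This operation replaces $z$ with $pz$ and multiplies all weights by $p$. Hence
\begin{equation}\label{scale} \int\a^{(p)}=p^{-k}\int\a.\end{equation}
Put $\A(W):=A_*^T(W)\otimes\ZZ_p/(z-1)$. The volume is a linear map $\A(Y_d)\to\QQ_p$, and the sequence $\A(Z_d)\to\A(Y_d)\to\A(U_d)\to0$ is exact.

\medskip

{\bf Lemma 3.} {\em (a) The $\ZZ_p$-module $\A(W)$ is spanned by invariant subvarieties contained in $W^{\mu_p}$.

(b) For every $\xi\in\A(Y_d)$, we have $N_d\int\xi\in\ZZ_p$.}

\medskip

{\tt Proof.} If $\mu_p$ acts non-trivially on an invariant subvariety $V$, then $V$ carries a semi-invariant rational function whose weight $k$ is prime to $p$. By (\ref{rel}), the class $[V]$ is a $\ZZ_p$-combination of invariant subvarieties of smaller dimension. Induction on dimension proves (a).

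We prove (b) by induction on $c_1(d)$, the case $d=0$ being trivial. By (a) and Lemma 2, we may assume that $\xi=[V]^{(p)}$, where $V\subset Y_{d'}$ and $d-pd'\in\M$. Since the $D_j$ are nef, $D_j(d)\geq pD_j(d')$. Hence $N_d$ is divisible by $p^{c_1(d')}N_{d'}$. Since $\dim V\leq c_1(d')$, the claim follows from (\ref{scale}). \qed

\medskip

Applying (b) to $[Y_d]$ for all primes, we find that $A_d\in\ZZ$.

\medskip

{\tt Step 5.} The error terms of our computation will lie in the following submodule $\J_d\subset\A(Y_d)$. It consists of the classes whose restriction to $U_d$ is a $\ZZ_p$-combination of classes
\[ \pi_*(\ev^*b\cap\eta),\qquad b\in A^j(X),\quad j\geq3,\quad\eta\in\A(M_d^\circ).\]
In particular, $\J_d$ contains all classes supported on $Z_d$. The next lemma is responsible for the factor $r$ in the exponent of Theorem 1.

\medskip

{\bf Lemma 4.} {\em If $d\in p^s\M$ and $\xi\in\J_d$, then $N_d\int\xi\in p^{es}\ZZ_p$.}

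\medskip

{\tt Proof.} For $s=0$ this is Lemma 3(b). We pass from $d$ to $pd$. Let $\xi\in\J_{pd}$. By Lemma 3(a) for $M_{pd}^\circ$, we may assume that each class $\eta$ in the expression for $\xi$ has the form $[V]^{(p)}$ with $V\subset M_d^\circ$. Extend each $\pi_*(\ev^*b\cap[V])$ from $U_d$ to a homogeneous class $\a$ on $Y_d$. It lies in $\J_d$ and has dimension $\leq c_1(d)-3$.

The corresponding combination of the classes $\a^{(p)}$ agrees with $\xi$ on $U_{pd}$. So the difference comes from $Z_{pd}$. By Lemmas 2 and 3(a), it is a combination of classes $[V]^{(p)}$ with $V\subset Z_d$. Such $[V]$ lie in $\J_d$ and have dimension $\leq c_1(d)-\kappa$.

Thus $\xi$ is a $\ZZ_p$-combination of classes $\a^{(p)}$, where $\a\in\J_d$ is homogeneous of dimension $\leq c_1(d)-e$. The number $N_{pd}$ equals $p^{c_1(d)}N_d$ times a $p$-adic unit. By (\ref{scale}), $N_{pd}\int\a^{(p)}$ is a $\ZZ_p$-multiple of $p^eN_d\int\a$. \qed

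\medskip

{\tt Step 6.} From now on $p\geq5$. Put $\Pi(w):=\prod_{k=1}^{p-1}(1+pw/k)$.

\medskip

{\bf Lemma 5.} {\em There is an odd power series $g(w)=g_1w+g_3w^3+\cdots$, whose coefficients lie in $p^3\ZZ_p$ and tend to $0$, such that}
\[ \log\Pi(w)=g(w+1)-g(w).\]

\medskip

{\tt Proof.} Let $h_n:=\sum_{k=1}^{p-1}k^{-n}$. Let $S_n$ be the polynomial with $S_n(0)=0$ and $S_n(w+1)-S_n(w)=w^n$. Define
\[ g(w):=\sum_{n\geq1}(-1)^{n-1}\frac{p^nh_n}{n}\,S_n(w).\]
By Wolstenholme's theorem, $h_1\in p^2\ZZ_p$ and $h_2\in p\ZZ_p$. The denominators of $S_1,S_2,S_3,S_4$ are $2,6,4,30$. So the first four summands lie in $p^3\ZZ_p[w]$. In general, $p(n+1)S_n\in\ZZ_p[w]$ by the von Staudt--Clausen theorem. Hence the $n$th summand has valuation at least $n-1-v_p(n(n+1))$. This is at least $3$ for $n\geq5$, and tends to infinity.

The substitution $k\mapsto p-k$ shows that $\Pi(-1-w)=\Pi(w)$. Consequently $g(w)+g(-w)$ is invariant under $w\mapsto w+1$. It therefore vanishes on $\ZZ$, and so vanishes identically by Strassmann's theorem. \qed

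\medskip

For any integer $k\geq0$ we obtain
\[ (pk)!=p^k\,(p-1)!^k\,k!\prod_{w=0}^{k-1}\Pi(w)=p^k\,(p-1)!^k\,k!\,\exp g(k).\]
Let $d\in p^s\M$, and write $\nu:=c_1(d)$. All $D_j(d)$ are divisible by $p^s$, and their sum is $\nu$. Since $g$ is odd, it follows that
\begin{equation}\label{fact}
\frac{N_{pd}}{p^\nu(p-1)!^\nu N_d}\equiv\exp(g_1\nu)\pmod{p^{3+3s}}.
\end{equation}

\medskip

{\tt Step 7.} Keep $d$, $s$, $\nu$ as above, and fix an integer $K\geq 3+3s$. Let $\iota:F\to M_{pd}^\circ$ be the inclusion of the fixed locus of $\mu_p$, so that $F\simeq M_d^\circ$. By Lemma 3(a), $[M_{pd}^\circ]=\iota_*\eta$ for some $\eta\in\A(F)$. Denote by $w_1,\dots,w_\nu$ the equivariant Chern roots of $E$. The self-intersection formula and Lemma 2(c) give
\[ \prod_{k=1}^{p-1}\prod_{a=1}^{\nu}(k+w_a)\ \cap\ \eta=[F].\]
Define polynomials $P_j$ in the Chern classes of $E$, homogeneous of degree $j$ and with coefficients in $\ZZ_p$, by
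\[ \sum_{j\geq0}P_j=\prod_{k=1}^{p-1}\prod_{a=1}^{\nu}(1+w_a/k)^{-1}.\]
A Chern monomial of degree $>\nu+K$ maps $\A(F)$ into $p^K\A(F)$. Indeed, applied to a subvariety of $M_d^\circ$, it produces a class of dimension $<-K$. Such a class is divisible by $z^K$, and $z$ becomes $pz$ on $F$. Hence
\[ \eta\equiv(p-1)!^{-\nu}\sum_{j\leq\nu+K}P_j\cap[F]\pmod{p^K}.\]

For each Chern monomial $P$, choose a homogeneous class $\{P\}$ on $Y_d$ which extends $\pi_*(P\cap[M_d^\circ])$, with $\{1\}=[Y_d]$. Extend $P\mapsto\{P\}$ to polynomials by $\ZZ_p$-linearity. Modulo $p^K$, the class
\[ [Y_{pd}]-(p-1)!^{-\nu}\sum_{j\leq\nu+K}\{P_j\}^{(p)}\]
vanishes on $U_{pd}$. So, modulo $p^K$, it is a combination of classes $[V]^{(p)}$ with $V\subset Z_d$. Take volumes and multiply by $p^\nu(p-1)!^\nu N_d$, which is $N_{pd}$ up to a unit. By Lemma 3(b), the error divisible by $p^K$ remains so. By (\ref{scale}) and Lemmas 1 and 4, the classes $[V]^{(p)}$ contribute multiples of $p^{\kappa+es}$. We obtain
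\begin{equation}\label{main}
p^\nu(p-1)!^\nu N_d\,G_{pd}\equiv N_d\int\Big\{\sum_{j\leq\nu+K}p^jP_j\Big\}\pmod{p^{e+es}}.
\end{equation}

Put $\sigma_n:=\sum_a[(w_a+1)^n-w_a^n]$. This is an integer polynomial in the Chern classes of $E$, and $\sigma_1=\nu$. By Lemma 5, in the $p$-adic completion of the ring of such polynomials,
\[ \sum_jp^jP_j=\prod_a\Pi(w_a)^{-1}=\exp\Big(-\sum_ng_n\sigma_n\Big)=\exp(-g_1\nu)\,(1+p^3\Psi).\]
Here $\Psi$ is a convergent series in $\sigma_3,\sigma_5,\dots$, with coefficients in $\ZZ_p$ and without constant term. Working modulo $p^K$, we may replace $\Psi$ with a polynomial of the same form.

By Lemma 2(b), $\sigma_n$ acts on $\A(M_d^\circ)$ as the pull-back by $\ev$ of the $n$th power sum of the Chern roots of $T_X$. This power sum is an integral class in $A^n(X)$. Therefore $\{\Psi\}\in\J_d$. By Lemma 4, the right side of (\ref{main}) is congruent to $\exp(-g_1\nu)A_d$ modulo $p^{3+es}$. Multiplying (\ref{main}) by (\ref{fact}), we conclude that
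\[ A_{pd}\equiv A_d\pmod{p^{e(s+1)}}\qquad\text{for all }d\in p^s\M.\]
This is Theorem 1 with $r=s+1$.

\section{Proof of Theorem 2}

Let $K_0^T(W)$ be the Grothendieck group of equivariant coherent sheaves on $W$. It is a module over $\ZZ[q,q^{-1}]$, where $q:=\chi^{-1}$. Every class on $Y_d$ has a Hilbert series, which is a Laurent polynomial with integer coefficients divided by a product of factors $1-q^k$. Put $\F_d:=R\pi_*\O^{vir}\in K_0^T(Y_d)$. Virtual localization in K-theory \cite{Qu}, with the fixed locus described in Step 4, shows that the Hilbert series of $\F_d$ is $G_d(q)$ (cf. \cite{GiL}).

We use Thomason's localization theorem \cite{Th}: the direct image map $K_0^T(W^{\mu_m})\to K_0^T(W)$ becomes an isomorphism after localization at the prime ideal $(\Phi_m)$. The Hilbert series of a sheaf with $k$-dimensional support has poles of order at most $k$. So, by Lemmas 1 and 2(a), the order of the pole of $G_d(q)$ at a primitive $m$th root of unity is at most
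\[ \dim Y_d^{\mu_m}\ \leq\ \sum_j\lfloor D_j(d)/m\rfloor.\]
The right side is the order of the zero of $\prod_j(q)_{D_j(d)}$ at this root. Hence $A_d(q)$ is a Laurent polynomial. Its coefficients are integers, since cyclotomic polynomials are monic.

\medskip

Next we expand near $q=1$. Let $\tau$ be the equivariant Riemann--Roch transformation of Edidin--Graham \cite{EG}. It takes values in $\prod_kA_k^T(W)_\QQ$ and commutes with proper direct images and with restrictions to open sets. It satisfies $\tau(V\otimes\G)=\ch(V)\cap\tau(\G)$ for vector bundles $V$, and $\tau(\O_W)=\td(TW)\cap[W]$ for smooth $W$. For $\G\in K_0^T(Y_d)$, the Hilbert series at $q=e^{-z}$ equals $\sum_kz^{-k}\int\tau_k(\G)$. To see this, push forward to $\AA_d$ and check the formula on $\O_{\AA_d}$.

Write $\nu=c_1(d)$, and let $y_1,\dots,y_\nu$ now denote the equivariant Chern roots of $TM_d^\circ$. For a symmetric power series $P$ in the $y_a$, with coefficients in $\CC[[z]]$, extend $\pi_*(P\cap[M_d^\circ])$ to a class $\sum_k\a_k$ on $Y_d$, and put
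\[ I(P):=\sum_kz^{-k}\int\a_k\ \in\ z^{-\nu}\CC[[z]].\]
By Lemma 1, $I(P)$ is well defined modulo $z^{\kappa-\nu}$. Terms of $P$ of total degree $j$ contribute multiples of $z^{j-\nu}$. Since $\F_d$ restricts to $R\pi_*\O$ on $U_d$, we have
\begin{equation}\label{one}
G_d(e^{-z})=\sum_{j\geq0}t_jz^{j-\nu}\equiv I\Big(\prod_a\frac{y_a}{1-e^{-y_a}}\Big)\pmod{z^{\kappa-\nu}},
\end{equation}
where the first equality defines the numbers $t_j$. In particular, $t_0=\int[Y_d]=G_d$. Put $b:=\sum_jD_j(d)(D_j(d)+1)/4$. At $q=e^{-z}$ we have $\prod_j(q)_{D_j(d)}=N_dz^\nu(1-bz+\cdots)$. It follows that
\begin{equation}\label{der} A_d(1)=N_dt_0=A_d,\qquad A_d'(1)=-N_d\,(t_1-bt_0).\end{equation}

\medskip

Now let $\z$ be a primitive $m$th root of unity, and put $q=\z e^{-z/m}$, so that $q^m=e^{-z}$. On the fixed loci $Y_d\subset Y_{md}$ and $M_d^\circ\subset M_{md}^\circ$, every equivariant sheaf splits into eigensheaves of $\mu_m$ as $\sum_{k=0}^{m-1}q^k\G_k$, with $\G_k$ equivariant for $T/\mu_m$. To such a sheaf we apply the transformation $\sum_k\z^ke^{-kz/m}\tau(\G_k)$. It extends to the localization at $(\Phi_m)$, and on $Y_d$ it computes the expansion of the Hilbert series at $q=\z e^{-z/m}$.

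By Thomason's theorem and the self-intersection formula, the localized class of $\O_{M_{md}^\circ}$ is the direct image of $\lambda_{-1}(\N^*)^{-1}$. Extend $R\pi_*\lambda_{-1}(\N^*)^{-1}$ from $U_d$ to $Y_d$. The direct image of this extension differs from $\F_{md}$ by a class supported on $Z_{md}$, and hence, after localization, on $Z_d$. The Chern roots of $E$ are $y_a-z$. Using Lemma 2(c), and replacing the index $k$ there with $m-k$, we find
\[ G_{md}(q)\equiv I\Big(\prod_a\Theta(y_a)\Big)\pmod{z^{\kappa-\nu}},\]
where
\[ \Theta(y):=\frac{y}{\prod_{k=0}^{m-1}\left(1-\z^{-k}e^{-y+kz/m}\right)}.\]

At $z=0$, the denominator of $\Theta$ is $1-e^{-my}$. For $0<k<m$, the second derivative of $\log(1-\z^{-k}e^{-t})$ at $t=0$ equals $|1-\z^k|^{-2}$. These numbers are symmetric under $k\mapsto m-k$, and their sum is $(m^2-1)/12$. So the coefficient of $yz$ in $\log\Theta$ is $\sum_k(k/m)|1-\z^k|^{-2}=(m^2-1)/24$. Thus
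\begin{equation}\label{theta}
\Theta(y)=C(z)\,\frac{y}{1-e^{-my}}\,\Big(1+\frac{m^2-1}{24}\,yz+\cdots\Big).
\end{equation}
Here $C(z)=1+O(z)$ does not depend on $y$, and the dots stand for terms of total degree $\geq3$.

By (\ref{one}) and homogeneity, $I(\prod y_a/(1-e^{-my_a}))\equiv G_d(e^{-mz})=G_d(q^{m^2})$. The term $yz$ in (\ref{theta}) matters only when $e=3$, and then $I(\sum y_a)=2t_1z^{1-\nu}$. Therefore
\[ G_{md}(q)\equiv C(z)^\nu\Big(G_d(q^{m^2})+\frac{m^2-1}{12}\,\frac{t_1z^2}{(mz)^\nu}\Big)\pmod{z^{e-\nu}}.\]
The same function $\Theta$ governs the $q$-factorials, since $1/(q)_{mk}=\prod_{n=1}^k\Theta(nz)/(nz)$. By (\ref{theta}),
\[ \prod_j(q)_{mD_j(d)}=C(z)^{-\nu}\prod_j(q^{m^2})_{D_j(d)}\ \Big(1-\frac{m^2-1}{12}\,bz^2+O(z^3)\Big).\]
Multiply the last two formulas. The factors $C(z)$ cancel, and we get
\[ A_{md}(q)\equiv A_d(q^{m^2})+\frac{m^2-1}{12}\,N_d\,(t_1-bt_0)\,z^2\pmod{z^e}.\]
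In view of (\ref{der}), and since $(q^m-1)^2=z^2+O(z^3)$, the two sides of the congruence in Theorem 2 agree to order $e$ at every root of $\Phi_m$. This completes the proof.

\section{Further implications and limitations}

{\bf A. A multiple cover formula.} Let $\gcd(d)$ denote the largest integer which divides $d\neq0$ in $\Lambda^*$. Define rational numbers $n_d$ by the Lambert expansion
\[ \sum_{d\in\M}A_dQ^d=1+\sum_{d\neq0}n_d\,\gcd(d)^{e}\,\frac{Q^d}{1-Q^d}.\]
Then {\em all $n_d$ lie in $\ZZ[1/6]$.} Indeed, by M\"obius inversion $n_d\gcd(d)^e=\sum_{k|\gcd(d)}\mu(k)A_{d/k}$. Suppose that $p\geq5$, and that $p^r$ with $r\geq1$ is the exact power of $p$ in $\gcd(d)$. The sum then splits into differences $\pm(A_{d/k}-A_{d/kp})$ with $k$ prime to $p$, and each of them is divisible by $p^{er}$. Thus, for $\kappa\geq3$, the period has the same arithmetic shape as the instanton expansion of the Yukawa coupling of a Calabi--Yau threefold.

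\medskip

{\bf B. Complete intersections.} Suppose that the $D_j$ are base point free. By the Quantum Lefschetz Theorem \cite{CGi}, the series $\sum A_dQ^d$ is the scalar term of the I-function of the Calabi--Yau complete intersection of type $(D_1,\dots,D_l)$ in $X$, that is, its fundamental period. So Theorem 1 gives supercongruences modulo $p^{3r}$ for the periods of all such complete intersections in all Fano manifolds with $\kappa\geq3$.

The exponent is determined by the ambient manifold. For instance, the sequence $(4k)!/k!^4$ inherits the exponent $3$ from $\CC P^4$, where one takes $D_1=4H$ and $D_2=H$. The regularized quantum period of the quartic threefold is a binomial transform of this sequence, and by Example 1 it retains only the exponent $1$.

\medskip

{\bf C. A test for mirrors.} The program of \cite{CCGGK} searches for Fano manifolds by listing Laurent polynomials and comparing their periods with quantum periods. The Corollary supplies a necessary condition which can be checked on the first few coefficients. If the constant terms of the powers of a Laurent polynomial violate one of its congruences for a given $i$, then the polynomial is not a mirror of any smooth Fano variety of index $i$, in any dimension.

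\medskip

{\bf D. The Gamma class, and what is left open.} For integers $k\geq0$, the number $(p-1)!^k\exp g(k)$ equals, up to sign, the value $\Gamma_p(pk)$ of Morita's Gamma function. So the characteristic class of $T_X$ which appears in Step 7 is a normalization of the inverse $p$-adic Gamma class. That class occurs in the Frobenius structure on the quantum connection conjectured by Bai--Pomerleano--Seidel \cite{BPS}. We neither use nor prove their conjecture. The exponent $3$ in Theorem 1 has a simple meaning in these terms: the logarithm of the class is odd, and its linear term is cancelled by the factorials.

For $p=2$ and $p=3$, Theorem 1 asserts integrality only. Also, both theorems concern one component of the J-function. The other components involve curves through special points of $X$, and for them the dimension count of Lemma 1 is not available.

\end{document}
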